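# The Rohlin invariant of a homotopy $S^1\times S^3$ vanishes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed smooth 4-manifold homotopy equivalent to $S^1\times S^3$ has Rohlin invariant zero. This is the topological consequence of the Furuta–Ohta conjecture that has motivated much of the work on it. It follows that Wall realization fails smoothly for $S^1\times S^3$. It also follows that a homology sphere of Rohlin invariant one admits no simply connected homology cobordism, which answers a question of Akbulut.

## 1. Introduction

Let $X$ be a closed oriented smooth 4-manifold with $\pi_1X=\mathbb Z$ and $H_2(X)=0$. These are exactly the smooth homotopy $S^1\times S^3$'s, and each is homeomorphic to $S^1\times S^3$ [FQ, 10.7A]. A *cross-section* is a closed smooth hypersurface $\Sigma$ that divides the universal cover $\tilde X$ into two submanifolds, each containing one end. It inherits a spin structure from $\tilde X$. The *Rohlin invariant* is
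$$\rho(X)=\sigma(Z)/8\in\mathbb Z/2,$$
where $Z$ is any compact smooth spin manifold with spin boundary $\Sigma$. It does not depend on $\Sigma$, because compact regions in $\tilde X$ have signature zero.

### Previous results

Whether $\rho(X)$ can be non-zero is a long-standing question. Scharlemann [Sch] showed that this is possible after one stabilization by $S^2\times S^2$.

Furuta and Ohta [FO] defined a count $\lambda_{FO}$ of irreducible flat $SU(2)$ connections on a $\mathbb Z[\mathbb Z]$-homology $S^1\times S^3$, and conjectured that $\lambda_{FO}\equiv\rho \pmod 2$. This would force $\rho=0$ when $\pi_1=\mathbb Z$. Ruberman and Saveliev proved the conjecture for mapping tori of finite-order diffeomorphisms of homology spheres [RS1]; their programme is surveyed in [RS2]. Mrowka, Ruberman and Saveliev [MRS] constructed a Seiberg–Witten lift $\lambda_{SW}$ of $\rho$ and conjectured that $\lambda_{SW}=-\lambda_{FO}$. Further cases and surgery formulas are in [LRS, Ma]. All these verifications concern special constructions.

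In another direction, Taubes [T2], Taniguchi [Tan], Daemi [Da] and Nozaki–Sato–Taniguchi [NST] exclude particular homology spheres, either as cross-sections or as ends of simply connected homology cobordisms. Their results need a hypothesis such as a non-standard definite filling or a non-trivial Frøyshov or filtered instanton invariant. None is known to follow from the Rohlin invariant being non-zero.

### New results

**Theorem A.** *Every smooth homotopy $S^1\times S^3$ has $\rho(X)=0$.*

So the Furuta–Ohta conjecture holds when $\pi_1X=\mathbb Z$, and $\lambda_{SW}(X)$ is then even. We do not prove the conjecture for general fundamental groups.

**Corollary B.** *If two homology 3-spheres are joined by a simply connected smooth homology cobordism, their Rohlin invariants vanish. In particular, if $Y$ has Rohlin invariant one, then $Y\#-Y$ bounds no contractible smooth manifold.*

This answers Akbulut's question [K, Problem 4.95]; see also [Da, §1].

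**Corollary C.** *No odd element of $L_5(\mathbb Z[\mathbb Z])\cong\mathbb Z$ is the surgery obstruction of a smooth normal cobordism from the identity of $S^1\times S^3$ to a homotopy equivalence. Every smooth homotopy $S^1\times S^3$ is smoothly s-cobordant to $S^1\times S^3$.*

**Corollary D.** *A smooth 2-knot in $S^4$ with group $\mathbb Z$ has Rohlin invariant zero.*

### Outline

In §2 we find a homology sphere $Y$ bounding two negative definite manifolds: $B_1$, with a periodic end modelled on $X$, and $B_0$, with an end modelled on $S^1\times S^3$. We cut the five-dimensional instanton moduli space of $B_i$ where the instanton is far down the periodic end. The cut is a compact 4-manifold whose boundary is a cross-section. A relative Pontryagin number of it defines an integer $\operatorname{def}(B_i)$ (§5). We prove three statements.

1. Modulo 48, $\operatorname{def}(B_i)$ is 24 times the Rohlin invariant of the model of the end (§6).
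2. The difference $\operatorname{def}(B_1)-\operatorname{def}(B_0)$ is a number determined by the Floer complex of $Y$ and the relative invariants of the $B_i$ (§7).
3. That number is proportional to a difference of traces of nilpotent operators, and so is zero (§4).

The analysis we use is the standard theory of Donaldson, Floer and Taubes, recalled in §3. The main Floer-theoretic input is Frøyshov's nilpotence theorem [Fr], and §4 follows his use of the surgery triangle. Section 2 is in the spirit of Freedman–Taylor [FT]. The integer $\operatorname{def}$ is an instanton analogue of the framing-corrected configuration space invariant of [KT].

## 2. Fillings with a periodic end

Fix a generator of $\pi_1X$ and a homeomorphism $\tilde X\approx\mathbb R\times S^3$ under which it acts as translation by 1. For an interval $J$, let $\tilde X_J$ be the subset corresponding to $J\times S^3$. It is simply connected.

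**Definition.** A *filling* of an oriented integral homology sphere $Y$, *modelled on* $X$, is a connected oriented smooth 4-manifold $B$ with boundary $Y$ and one end, such that:

* the end is identified with $\tilde X_{(-\infty,0)}$ by an orientation-preserving diffeomorphism;
* the compact topological manifold $\hat B=B\cup\{-\infty\}$ has $H_1(\hat B;\mathbb Z)=0$ and intersection form $\langle-1\rangle^b$ for some $b\ge0$.

**Lemma 2.1.** *For some $k$, there is a smoothly embedded integral homology sphere $Y_*$ in $\tilde X\#k\overline{\mathbb{CP}}{}^2$ separating the two ends. The two sides $B_-$ and $B_+$ are fillings of $Y_*$ and $-Y_*$. Both are modelled on $X$, with opposite generators of $\pi_1X$.*

*Proof.* For a connected cross-section $S$ write $\tilde X=L\cup_SR$, where $L$ contains the negative end. Mayer–Vietoris gives $H_1(S)\cong H_1(L)\oplus H_1(R)$. Alexander duality in $\tilde X\cup\{\pm\infty\}\approx S^4$ shows that $H_1(L)$ and $H_1(R)$ have isomorphic torsion.

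*Step 1: we may assume $H_1(S)$ is free.* Start with any such $L_0$, and take a translate $L_1$ with $L_0\subset\tilde X_{(-\infty,t)}\subset L_1$ for some $t$. Then $H_1(L_0)\to H_1(L_1)$ is zero. Build $L_1$ from $L_0$ with handles of index 1, 2 and 3. After the 1-handles are attached, the first homology is $H_1(L_0)\oplus\mathbb Z^r$. The 2-handles define a homomorphism
$$\partial:\mathbb Z^m\to H_1(L_0)\oplus\mathbb Z^r$$
whose image contains $H_1(L_0)$. The subgroup $\partial^{-1}H_1(L_0)$ is a direct summand, so after handle slides it is spanned by some of the 2-handles. Attach only those. The result $L$ has connected boundary and $H_1(L)=\mathbb Z^r$. Hence $H_1(\partial L)$ is free.

*Step 2: we may also assume $\pi_1S$ surjects onto $\pi_1L$ and $\pi_1R$.* Both groups are finitely generated. Transfer to $L$ neighbourhoods of arcs in $R$ that represent generators of $\pi_1R$. Then do the same with $L$ and $R$ interchanged. Each move adds a free generator to $\pi_1S$ and to the group of the enlarged side, and does not change the group of the other side. So both maps become surjective, and $H_1(S)$ stays free.

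*Step 3.* Let $K_L,K_R\subset\pi_1S$ be the two kernels. By van Kampen's theorem, $K_LK_R=\pi_1S$. The images of $K_R$ and $K_L$ in $H_1(S)$ lie in $H_1(L)\oplus0$ and $0\oplus H_1(R)$ respectively, so they equal these summands. Hence a basis of $H_1(S)$ is represented by a link in $S$, each component of which is null-homotopic in $L$ or in $R$.

Choose generically immersed discs for these null-homotopies, and blow up all double points. Only copies of $\overline{\mathbb{CP}}{}^2$ are needed, because two transverse *unoriented* sheets are complex lines in some oriented chart. The proper transforms are disjoint embedded discs. Transfer a neighbourhood of each disc to the other side.

The new hypersurface $Y_*$ is obtained from $S$ by integral surgery on the link. Since the link represents a basis of $H_1(S)$, Poincaré duality shows that its meridians are null-homologous in its complement. Therefore $H_1(Y_*)=0$, whatever the framings.

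By Mayer–Vietoris, $H_1(B_\pm)=0$. The forms of $B_\pm$ are orthogonal summands of $\langle-1\rangle^k$, so they are diagonal. ∎

Attaching the trace of a $(-1)$-surgery on a knot to a filling gives another filling. We call this an *elementary extension*.

**Lemma 2.2.** *There is a homology sphere $Y$ with two fillings $B_1$ and $B_0$, obtained by sequences of elementary extensions from $B_-$ and from $(-\infty,1]\times S^3$ respectively.*

*Proof.* Like every homology sphere, $Y_*$ is obtained from $S^3$ by $\pm1$ surgeries on a link with zero linking numbers. Let $Y$ be the result of performing only the $(-1)$-surgeries. A $(+1)$-surgery is undone by a $(-1)$-surgery on the dual knot. So $Y$ is also obtained from $Y_*$ by successive $(-1)$-surgeries on knots in homology spheres. ∎

## 3. Analytic background

Let $\theta$ be the trivial $SU(2)$ connection on a homology sphere $Y$, and let $\alpha,\beta$ denote critical points of a small perturbation of the Chern–Simons functional. Write $M(\alpha,\beta)_k$ for the moduli space of trajectories of index $k$ from $\alpha$ at $-\infty$ to $\beta$ at $+\infty$. We do not divide by translation.

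When doing gauge theory on a filling $B$, we attach $[0,\infty)\times Y$ without changing notation. The metric is a product on this cylinder and periodic on the other end. Write $M(B,\alpha)_k$ for the moduli space of finite-energy perturbed instantons of index $k$ with limit $\alpha$ on the cylinder.

### 3.1 Standard results

We use the following three results. For a periodic end they are due to Taubes [T2]. His admissibility condition holds because each $\tilde X_J$ is simply connected and has the homology of $S^3$. For cylindrical ends see [D3], and for manifolds with one end of each kind see also [Tan].

**(A1) Decay and index.** An instanton of small energy on a long segment of $\tilde X$ has a gauge in which the connection form is small and decays exponentially away from the ends of the segment. Thus finite-energy instantons are exponentially asymptotic to the trivial connection on a periodic end, and a non-flat one on $\tilde X$ has positive integral charge.

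The deformation operator on $B$ is Fredholm for small exponential weights, and its index is given by the same formula as for an end $(-\infty,0]\times S^3$. For limit $\theta$ and charge $\kappa$ the index is $8\kappa-3$. The trivial connection on $B$ is isolated and unobstructed.

**(A2) Compactness and gluing.** A sequence in $M(B,\alpha)_k$ has a subsequence converging to a solution on $B$ followed by a possibly empty broken trajectory. Energy is lost only in bubbles and in instantons on $\tilde X$ that escape along the periodic end. The number $k$ is the sum of the indices of the pieces, plus 3 for each intermediate limit $\theta$, plus 8 for each unit of charge lost. Unobstructed pieces can be glued along the cylinder in the usual way. Orientations are compatible with gluing and with the addition of instantons [D2].

For the third result, define the *standard bundle* $\mathbb U_0$ over $N\times N$, for any oriented Riemannian 4-manifold $N$. It is the $SO(3)$ bundle equal to $\mathrm{pr}_1^*\Lambda^+$ off the diagonal and to $\mathrm{pr}_1^*\Lambda^-$ near the diagonal, glued using Clifford multiplication by the unit normal vector. Its restriction to $\{z\}\times N$ has charge one. It carries the connection obtained by splicing an instanton of centre $z$ and small scale $\lambda$ into the trivial connection.

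**(A3) The collar** ([T1, D1], [DK, Chapters 7 and 8], [T2]). For small $\lambda_0$, deforming the spliced connections to solutions gives an open embedding
$$\Phi:B\times(0,2\lambda_0)\to M(B,\theta)_5$$
onto a set of regular points. The set $\Phi(B\times(0,\lambda_0])$ is closed. Every sequence that bubbles eventually lies in $\Phi(B\times(0,\lambda_0))$. By construction, the universal $SO(3)$ bundle restricts to $\mathbb U_0$ over $\Phi(B\times\{\lambda_0\})\times B$.

The same holds, translation-equivariantly, for $\mathbb R\times Y$ and $M(\theta,\theta)_5$. As $z$ moves out along the cylinder of $B$, the translates of $\Phi(z,\lambda_0)$ converge, as connections on the standard bundle, to the corresponding connections on $\mathbb R\times Y$.

The construction in (A3) is uniform in $z$, because the geometry is bounded and $d^+(d^+)^*$ has a positive lower bound on $L^2$. That bound follows from $b_1(Y)=0$, from $b^+(\hat B)=0$, and from the vanishing of $H^2(X)$ with coefficients in every flat unitary line bundle. The convergence statement follows from uniqueness of the small correction term.

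### 3.2 Perturbations

We choose perturbations that disturb neither the collar nor the reducibles. On $Y$ we use functions $F(\tau_1,\dots,\tau_m)$. Each $\tau_i$ is the average, over a small disc of base points, of a conjugation-invariant function $h_i$ of the holonomies around finitely many loops. We require that each $h_i$ vanish near the commuting tuples and that $F$ vanish near $0$. On $B$ we use this perturbation along the cylinder. We also add finitely many compactly supported holonomy perturbations [D2], each multiplied by a cut-off factor of the same form $F(\tau)$.

These perturbations vanish near reducible connections. They also vanish at every connection that is nearly trivial outside a sufficiently small ball, since few of the loops meet that ball. Near an irreducible connection the restrictions cost nothing, because we can include two loops with non-commuting holonomy.

The usual induction on the index [D3, §5.5] therefore applies. We may assume that the critical points are non-degenerate and that irreducible solutions of index at most 5 are regular, with one exception. At each stage the non-regular solutions form a compact set (modulo translation on the cylinder), since solutions near a regular broken solution are regular, and solutions close to bubbling lie in the collar. The exception is the part of $M(B,\theta)_5$ where the instanton escapes along the periodic end. We cut that part off in §5.

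The reducibles of index at most 5 on $B$ are the trivial connection, of index $-3$, and $b$ points of $M(B,\theta)_5$, one for each pair $\pm e$ with $e^2=-1$. After a local perturbation as in [D1], each of these $b$ points has a neighbourhood that is a cone on $\mathbb{CP}^2$.

The index count in (A2) now gives a fact we use repeatedly.

**(A4)** *In index at most 5, charge can be lost only in $M(B,\theta)_5$ or $M(\theta,\theta)_5$. In that case exactly one unit is lost, and the rest of the limit is trivial.*

## 4. A trace identity in Floer theory

We use Frøyshov's $\mathbb Z/8$-graded complex $(CF^*(Y),d)$ with rational coefficients [Fr]. Index-one trajectories into and out of $\theta$ define $\delta:CF^4\to\mathbb Q$ and $\delta'\in CF^1$, with $\delta d=0$ and $d\delta'=0$. We set $\delta=0$ in other degrees.

Over the space of irreducible connections on the band $(-1,1)\times Y$, consider the $SO(3)$ bundle associated to a base point $(0,y_0)$. Choose a generic pair $s=(s_1,s_2)$ of sections of its complexification, and let $\mathcal V$ be the codimension-four locus where they are dependent. We also write $\mathcal V$ for its preimage under restriction to the band. Define
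$$v\alpha=\sum_\beta\#\big(M(\alpha,\beta)_4\cap\mathcal V\big)\,\beta .$$
We need the following known results.

**(F1)** [Fr, §3.1, due to Donaldson and Furuta]. We have $dv\alpha-vd\alpha+2\delta(\alpha)\delta'=0$. For a non-trivial admissible bundle, $v$ is a cochain map.

**(F2)** [Fr, §§3.2–3.3]. Let $W$ be a negative definite cobordism between homology spheres with $H_1(W)=0$. Let $W^*$ be its cochain map, and let the cochain $\delta'_W$ count index-zero solutions with incoming limit $\theta$. For every cocycle $\xi$,
$$\delta W^*\xi=\delta\xi,\qquad vW^*\xi-W^*v\xi+2\delta(\xi)\,\delta'_W\in\operatorname{im}d+\mathbb Q\delta'.$$
The second formula also holds for a cobordism from a homology sphere to a non-trivial admissible bundle. The proof is the same, and there is then no $\delta'$ term.

**(F3)** [Fr]. The operator $v^2-64$ is nilpotent on the Floer cohomology of a non-trivial admissible bundle, and on the reduced Floer cohomology of a homology sphere. The reduced group equals $HF^*(Y)$ when $\delta$ and $\delta'$ vanish on cohomology.

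**(F4)** Floer's triangle ([BD, Sca]; see also [DLMS, §2]). For a knot in $Y$, the sequence
$$HF^*(Y)\xrightarrow{W^*}HF^*(Y_{-1})\xrightarrow{V^*}HF^*(Y_0)$$
is exact. Here $W$ is the trace of the $(-1)$-surgery with the trivial bundle, and $Y_0$ carries the non-trivial admissible bundle. The composite $W\cup V$ contains a sphere of square $-1$ on which the $SO(3)$ bundle has $w_2\neq0$.

For a filling $B$ of $Y$, put
$$\psi_B=\sum_\alpha\#M(B,\alpha)_0\;\alpha\in CF^0(Y).$$
By (A4), no charge is lost in moduli spaces of dimension at most one. So $\psi_B$ has the same formal properties as $\delta'_W$ for a cobordism from $S^3$. Modulo coboundaries it is independent of compactly supported changes of metric and perturbation, and
$$d\psi_B=\delta',\qquad \psi_{B\cup W}\equiv W^*\psi_B+\delta'_W \pmod{\operatorname{im}d}. \tag{1}$$
In both formulas the last term comes from the trivial connection on $B$.

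Define
$$v_B\,\xi=v\xi+2\delta(\xi)\,\psi_B .$$
By (F1) and (1), $v_B$ commutes with $d$. Call $B$ *good* if $v_B^2-64$ is nilpotent on $HF^*(Y)$ for every choice of auxiliary data.

**Lemma 4.1.** *An elementary extension $B'=B\cup W$ of a good filling is good.*

*Proof.* Let $\xi$ be a cocycle on $Y$. The cochain $\delta'$ of $Y_{-1}$ is exact by (1). So, modulo coboundaries, (F2) and (1) give
$$v_{B'}W^*\xi-W^*v_B\xi\equiv2\delta(\xi)\,\big(\psi_{B'}-W^*\psi_B-\delta'_W\big)\equiv0.$$
Similarly, for a cocycle $\xi$ on $Y_{-1}$,
$$V^*v_{B'}\xi-vV^*\xi\equiv2\delta(\xi)\,\big(V^*\psi_{B'}+\delta'_V\big).$$

By gluing, the last bracket represents the count of index-zero solutions on $B\cup W\cup V$. This class vanishes. To see this, stretch the neck around the $(-1)$-sphere of (F4). A limiting solution has index at least $-1$ on $\overline{\mathbb{CP}}{}^2$, since its charge there is at least $1/4$. On the other summand it is irreducible, and so has index at least $0$. The total index is then at least $-1+3+0=2$. So the index-zero moduli spaces are empty when the neck is long.

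Thus the exact sequence (F4) intertwines $v_B$, $v_{B'}$ and $v$. The polynomial $t^2-64$ acts nilpotently on the two outer terms, and hence on the middle one. ∎

**Proposition 4.2.** *For the fillings of Lemma 2.2, the cochain $\xi=\psi_{B_1}-\psi_{B_0}$ is a cocycle, and $\delta v\xi=0$.*

*Proof.* The filling $(-\infty,1]\times S^3$ is good because $HF^*(S^3)=0$.

Both $Y_*$ and $-Y_*$ have fillings, so by (1) the cochain $\delta'$ is exact for both. Under orientation reversal, $\delta'$ for $-Y_*$ is dual to $\delta$ for $Y_*$. Hence $\delta$ and $\delta'$ both vanish on $HF^*(Y_*)$. There $v_{B_-}=v$, so $B_-$ is good by (F3). By Lemma 4.1, $B_0$ and $B_1$ are good.

By (1), $d\xi=0$. On $CF^0(Y)$ we have $v_{B_1}=v_{B_0}=v$, so on that summand
$$v_{B_1}^2-v_{B_0}^2=2\,(\delta v)(\,\cdot\,)\;\xi .$$
Each operator on the left has trace $64\dim HF^0(Y)$ on $HF^0(Y)$. The operator on the right has trace $2\delta v\xi$. ∎

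## 5. The defect of a filling

Let $B$ be a filling modelled on $X$, and put $M=M(B,\theta)_5$. Let $\mathbb U$ be the universal $SO(3)$ bundle over the product of the irreducible part of $M$ with $B$. Let $\mathbb E_x$ be its restriction at a point $x\in B$.

Choose a smooth function $\phi:\tilde X\to[0,1]$ equal to 1 on $\tilde X_{(-\infty,-1]}$ and to 0 on $\tilde X_{[0,\infty)}$. Let $\phi_n$ be its translate by $-n$, regarded as a function on $B$, and set
$$\ell_n(A)=\frac1{8\pi^2}\int_B\phi_n\,|F_A|^2 .$$
This measures the charge to the left of position $-n$.

Say that $A$ is *$\varepsilon$-trivial* on a connected region if it has a gauge there in which the connection form $a$ decays exponentially at infinity and $\sum\sup|a|<\varepsilon$. The sum is over the compact core of $B$ and the unit segments of its ends. For small $\varepsilon$, two such gauges differ by a map uniformly close to a constant.

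**Lemma 5.1.** *Given $\varepsilon>0$, there is a compact region $O\subset\tilde X$, bounded by two connected cross-sections and containing $\tilde X_{[-1,0]}$ in its interior, with the following property. For all large $n$, every $A\in M$ with $\frac14\le\ell_n(A)\le\frac34$ is $\varepsilon$-trivial on both components of the complement of the translate $O_n\subset B$.*

*Proof.* Otherwise there are counterexamples $A_j$, for regions $O^j$ exhausting $\tilde X$ and integers $n_j$ tending to infinity as fast as we like. After translation by $n_j$, a subsequence converges to a possibly ideal instanton on $\tilde X$. This limit has non-zero charge, since otherwise $\ell_{n_j}(A_j)$ would tend to an integer by (A1) and (A2).

By (A4), the limit has charge one, no other energy is lost, and $A_j$ converges to the trivial connection on the core and the cylinder. So the energy outside the translate of $O^j$ tends to zero. The decay estimates now give a contradiction. ∎

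Fix a small $\varepsilon$, such a region $O$, and a large $n$, and write $\ell=\ell_n$. We may assume $\ell<\frac14$ on the cones around the reducibles.

Along a sequence escaping down the periodic end, $\ell\to1$. So the non-regular points of $\{\ell\le\frac34\}$ form a compact set, which we remove by a further small perturbation as in §3.2. By (A2), the conclusion of Lemma 5.1 persists with $2\varepsilon$ in place of $\varepsilon$.

Now take $\lambda_0$ small, and put
$$M'=M\setminus\Phi(B\times(0,\lambda_0)).$$
Identify $\partial M'$ with $B$ by $\Phi(\,\cdot\,,\lambda_0)$. Orient $M'$ so that this identification preserves orientation. This agrees with the orientation in (A2) up to a universal sign.

On $B=\partial M'$ the function $\ell$ is uniformly close to $\phi_n$. Choose a regular value $a_0\in(\frac14,\frac34)$ of both $\ell$ and $\ell|_B$, and define
$$Q=\{A\in M':\ell(A)=a_0\}.$$
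By (A2), (A3) and Lemma 5.1, $Q$ is a compact 4-manifold. Its boundary is a cross-section
$$\Sigma\subset\tilde X_{(-n-1,-n)},$$
which need not be connected. Orient $Q$ as part of the boundary of $\{\ell\le a_0\}$. It can then be glued in place of the part $L_\Sigma$ of $B$ lying to the left of $\Sigma$.

Let $Z$ be any compact oriented smooth manifold glued to the right of $\Sigma$. Form
$$P=Q\cup_\Sigma Z,\qquad \hat Z=\{-\infty\}\cup L_\Sigma\cup_\Sigma Z .$$
The first is a closed smooth manifold, and the second is a closed topological manifold.

For $x$ to the right of $O_n$, (A3) identifies $\mathbb E_x|_\Sigma$ with $\Lambda^+|_\Sigma$. So $\mathbb E_x|_Q$ and $\Lambda^+_Z$ glue to an $SO(3)$ bundle $\mathbb F$ over $P$. Its isomorphism class does not depend on $x$, which ranges over a connected set. Define
$$\operatorname{def}(B)=p_1(\mathbb F)[P]-2\chi(\hat Z)-3\sigma(\hat Z). \tag{2}$$

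This does not depend on $Z$. Indeed, $p_1(\Lambda^+)=2\chi+3\sigma$ on closed smooth manifolds, and all three terms are additive under cutting and pasting. We will not need independence of the other choices.

## 6. The defect determines the Rohlin invariant

**Proposition 6.1.** *If $B$ is modelled on $X$, then $\operatorname{def}(B)\equiv24\,\rho(X)\pmod{48}$.*

*Proof.* Choose a segment $O'=\tilde X_{[p,q]}$ of the periodic end containing $O_n$ in its interior. Choose a closed simply connected smooth spin manifold $N$ containing a neighbourhood of $O'$ as a separating subset. To construct $N$, cap off cross-sections on both sides of $O'$ with spin manifolds, and then do spin surgeries on loops away from $O'$.

Write $N\setminus O'=N_l\sqcup N_r$, and let $Z$ be the part of $N$ to the right of $\Sigma$. Then $\hat Z$ is simply connected, and
$$H_2(N)=H_2(N_l)\oplus H_2(N_r),\qquad H_2(N_r)=H_2(\hat Z),\qquad \sigma(\hat Z)=\sigma(Z)\equiv8\rho(X)\pmod{16}.$$

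*Step 1: moving the family to $N$.* Let
$$K=Q\cup\tilde X_{[-n-1,-n]}\subset M',$$
where the second piece lies in $\partial M'=B$. Every connection in $K$ is nearly trivial on the two components of $B\setminus O_n$. Any two gauges exhibiting this differ by nearly constant maps. So, by a partition of unity, such gauges can be chosen continuously over $K$ up to constant gauge transformations. Over $K\cap B$ we use the gauge provided by the standard bundle.

Cutting off the connection forms deforms $K$ to a family that is flat and trivialized outside a compact subset of the interior of $O'$. Extend these connections trivially over $N_l$ and $N_r$. This gives an $SO(3)$ bundle over $K\times N$, equal to $\mathbb U_0$ over $(K\cap B)\times N$.

Glue its restriction over $Q\times N$ to $\mathbb U_0|_{Z\times N}$. We get a bundle $\mathbb U_N$ over $P\times N$ with these properties:

* it has charge one on each $\{\mathrm{pt}\}\times N$;
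* over $P\times N_l$ it is pulled back from $P$;
* over $P\times N_r$ it is the pull-back of $\mathbb F$ away from the diagonal $\Delta=\{(z,z):z\in N_r\}$, and it is standard near $\Delta$.

*Step 2: the bundles lift to $SU(2)$.* This argument is from [AMR]. Locally in the parameter, our bundles lift to families of $SU(2)$ bundles on $N$, with transition maps defined up to sign. The coupled Dirac operator on $N$ is a real operator of index $-1-\sigma(N)/4$, which is odd. So $-1\in SU(2)$ acts as $-1$ on its real determinant line. Tensoring the local lifts with this line removes the sign ambiguity.

Hence the bundles over $K\times N$ and $P\times N$ both have $w_2=0$. Let $U$ be an $SU(2)$ lift of $\mathbb U_N$.

*Step 3: $P$ is spin.* The bundle $TM|_K$ is the index bundle of the deformation operators on $B$. Its class in $KO(K)$ is unaffected by the perturbation and by the deformation in Step 1.

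Let $\mathbb E_l$ and $\mathbb E_r$ be the bundles over $K$ at base points to the left and right of $O'$. They are spin by Step 2. On the two sides of $O'$, in $B$ and in $N$, the operators are fixed operators tensored with $\mathbb E_l$ and $\mathbb E_r$. By excision for families, the index bundles on $B$ and on $N$ differ by an integer combination of $\mathbb E_l$ and $\mathbb E_r$.

On $N$, the deformation operator has the symbol of the Dirac operator
$$\Gamma(S^-\otimes_{\mathbb H}S^+\otimes\mathfrak g)\to\Gamma(S^+\otimes_{\mathbb H}S^+\otimes\mathfrak g),$$
where $\mathfrak g$ is the adjoint bundle. The coefficient bundle $S^+$ is trivial outside a ball in $N_r$. By excision again, replacing it with the trivial quaternionic line changes the index bundle by a multiple of $\mathbb E_r$. The resulting family is quaternion-linear, so its index bundle has $w_1=w_2=0$. Therefore $w_2(TM|_K)=0$.

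A spin structure on $TM|_K$ induces spin structures on $Q$ and on $\tilde X_{(-n-1,-n)}$ that agree along $\Sigma$. The second manifold is simply connected, so its spin structure is the one induced from $N$. Hence $P=Q\cup_\Sigma Z$ is spin.

*Step 4: a characteristic number.* Let $c=c_2(U)$, so that $c=-\frac14p_1(\mathbb U_N)$ rationally. Let $\{a_i\}$ be a basis of $H_2(N)$, and let $(q^{ij})$ be the inverse of the intersection matrix. Since $N$ is simply connected and the charge is one, the Künneth formula gives
$$c^2[P\times N]=2\,c[P\times\{x\}]+\sum_{i,j}q^{ij}\,\big((c/a_i)\cup(c/a_j)\big)[P].$$

By Step 1, $c/a=0$ for $a\in H_2(N_l)$. Over $P\times N_r$ we have
$$c=\mathrm{PD}(\Delta)-\tfrac14\,p_1(\mathbb F)\times1 .$$
Thus $c[P\times\{x\}]=1-\frac14p_1(\mathbb F)[P]$. For $a\in H_2(N_r)$, the class $c/a$ is the Poincaré dual of $a$ in $P$. So the double sum equals $b_2(\hat Z)$, and by (2),
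$$c^2[P\times N]=\chi(\hat Z)-\tfrac12p_1(\mathbb F)[P]=-\tfrac12\big(\operatorname{def}(B)+3\sigma(\hat Z)\big). \tag{3}$$

*Step 5: integrality.* On the spin 8-manifold $P\times N$, the half-spinor bundles are real and $U$ is quaternionic. So the Dirac operator coupled to $U$ has even complex index. This index is
$$\Big\langle\Big(2-c+\frac{c^2}{12}\Big)\,\hat A(P)\hat A(N),\,[P\times N]\Big\rangle .$$
By Rohlin's theorem for the smooth spin manifolds $P$ and $N$, each of $\hat A(P)$ and $\hat A(N)$ is 1 plus twice an integral class. Hence $c^2[P\times N]\equiv0\pmod{24}$. By (3),
$$\operatorname{def}(B)\equiv-3\sigma(\hat Z)\equiv24\rho(X)\pmod{48}.\qquad∎$$

## 7. Comparing two fillings

**Proposition 7.1.** *Let $B_0$ and $B_1$ be fillings of $Y$, possibly modelled on different manifolds. Use the same data on $Y$ and the same small $\lambda_0$ for both. Then*
$$\operatorname{def}(B_1)-\operatorname{def}(B_0)=\pm\,\delta v(\psi_{B_1}-\psi_{B_0}).$$

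In this section, signs written $\pm$ depend only on orientation conventions. They do not depend on the filling or on the critical point.

Let $E$ be an $SO(3)$ bundle over a compact oriented 4-manifold $R$, and let $s$ be a pair of independent sections of $E\otimes\mathbb C$ over $\partial R$. We write $p_1(E;s)[R]$ for the relative Pontryagin number. It is minus the signed number of points at which a generic extension of $s$ is dependent.

### 7.1 Counts on the cylinder

For a solution $A$ with limit $\theta$ at $+\infty$, let $e_t(A)$ be the drop of the perturbed Chern–Simons functional between time $t$ and $+\infty$, measured in units of charge. Choose $0<\eta<\frac12$ smaller than the total drop of every non-constant trajectory ending at $\theta$. Take $\lambda_0$ small compared with $\eta$. Then adjust $\eta$ slightly so that all the level sets below are regular.

For an irreducible generator $\alpha$ of $CF^0$, and for $\theta$, put
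$$R_\alpha=\{A\in M(\alpha,\theta)_5: e_0(A)=\eta\},\qquad R_\theta=\{A\in M'(\theta,\theta): e_0(A)=\eta\}.$$
Here $M'(\theta,\theta)$ is $M(\theta,\theta)_5$ with the part of the collar of scale less than $\lambda_0$ removed. These are 4-manifolds. The boundary of $R_\theta$ is a compact hypersurface $\Gamma\subset(-\frac12,\frac12)\times Y$.

Choose $s$ so that $\mathcal V$ is transverse to all trajectory spaces of dimension at most 5, to the level sets $e_0=\eta$ in them, and to $\Gamma$. In particular $\mathcal V$ misses $\Gamma$.

Suppose a sequence in $\mathcal V\cap\{e_0=\eta\}$ converges, without bubbling, to a broken solution. By the choice of $\eta$, the band $(-1,1)\times Y$ sees the *last* trajectory of the limit. That trajectory lies in $\mathcal V\cap\{e_0=\eta\}$, so transversality gives:
$$\text{the last trajectory has index at least }5. \tag{4}$$
It follows that $R_\alpha\cap\mathcal V$ and $R_\theta\cap\mathcal V$ are finite. Define $D:CF^0\to\mathbb Q$ by $D\alpha=\#(R_\alpha\cap\mathcal V)$.

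**Lemma 7.2.** *On cocycles, $D=\pm\delta v$.*

*Proof.* Consider the oriented 1-manifold
$$\{A\in M(\alpha,\theta)_5\cap\mathcal V: e_0(A)\ge\eta\}.$$
Its boundary is $R_\alpha\cap\mathcal V$. We list its ends.

There is no bubbling, by (A4). A broken limit cannot pass through $\theta$ at an intermediate stage, since that needs index at least $1+3+5$. As $e_0\ge\eta$, the band therefore does not see the trivial connection. So it sees a trajectory in $\mathcal V$, which has index at least 4. Two kinds of end remain:

* a point of $M(\alpha,\beta)_4\cap\mathcal V$, followed by an index-one trajectory from $\beta$ to $\theta$;
* an index-one trajectory from $\alpha$ to $\beta$, followed by a point of $M(\beta,\theta)_4\cap\mathcal V\cap\{e_0>\eta\}$.

The first kind contributes $\pm\delta v\alpha$. The set of points in the second item is finite by the same compactness argument; call its signed count $G\beta$. Then the second kind contributes $\pm Gd\alpha$. Hence $D\pm\delta v\pm Gd=0$. ∎

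### 7.2 A compact cobordism

Let $B$ be either filling. For a large integer $T$, let $M_T$ be
$$\{A\in M':\ \ell(A)\le a_0,\ e_T(A)\le\eta\}$$
with open cones around the $b$ reducibles removed.

This space is compact by (A2) and (A4). Bubbling is excluded because the collar has been removed. Escape along the periodic end would give $\ell\to1$. Breaking along the cylinder would give $e_T>\eta$.

As $T\to\infty$, the function $e_T$ tends to zero uniformly on $Q$ and on the cones. So for large $T$,
$$\partial M_T=\big(Q\cup_\Sigma B_T\cup_{\Gamma_T}R_T\big)\ \sqcup\ \big(b\text{ links of reducibles}\big).$$
Here $R_T=M_T\cap\{e_T=\eta\}$. Its boundary $\Gamma_T$ lies in $(T-\frac12,T+\frac12)\times Y$, and $B_T\subset B=\partial M'$ is the region between $\Sigma$ and $\Gamma_T$.

Let $\mathbb E=\mathbb E_{(T,y_0)}$. Then $p_1(\mathbb E)[\partial M_T]=0$. We compute the contribution of each piece.

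*The links.* On the link of a reducible, $\mathbb E\cong\mathbb R\oplus\mathcal O(1)$, so its Pontryagin number is $1$ or $-1$. The sign compares two orientations of the determinant line: the complex orientation at the reducible, and the orientation obtained by adding an instanton to the trivial connection.

This comparison is local, as in [D2]. The two connections can be deformed to be trivial outside a neighbourhood of a connected surface representing the class $e$, and then joined by a path supported there. The same disc bundle embeds in $\overline{\mathbb{CP}}{}^2$ as a neighbourhood of a surface representing a generator. By excision, the sign is the one for the unique reducible on $\overline{\mathbb{CP}}{}^2$. There the collar contributes $p_1(\Lambda^+)-4=-1$, so the link contributes $+1$. Thus the links contribute $b$ in total.

*The face $R_T$.* Pull back $s$ by restriction to $(T-1,T+1)\times Y$, and let $\mathcal V_T$ be the dependence locus. Consider points $A_j\in R_{T_j}$ with $T_j\to\infty$. There is no bubbling. By (A4) no charge escapes along the periodic end, since $e_{T_j}=\eta$. So, after passing to a subsequence, the restrictions to the translated band converge to a non-constant trajectory. In particular they are irreducible, and $s$ is defined on $R_T$ for large $T$.

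If also $A_j\in\mathcal V_{T_j}$, then (4) shows that the last trajectory has index at least 5. The index count leaves two possibilities for the limit:

* a point of $M(B,\alpha)_0$, followed by a point of $R_\alpha\cap\mathcal V$;
* the trivial connection on $B$, followed by a point of $R_\theta\cap\mathcal V$.

All the pieces are unobstructed. In the second case the $SO(3)$ gluing parameter is cancelled by the stabilizer of the trivial connection. So in both cases, gluing identifies a neighbourhood of the trajectory in its five-dimensional moduli space with an open subset of $M$. The restrictions to the translated band converge in $C^1$ as $T\to\infty$. Each such pair therefore gives exactly one transverse point of $R_T\cap\mathcal V_T$, and none lies on $\Gamma_T$. Hence
$$p_1(\mathbb E;s)[R_T]=\pm D\psi_B\pm\#(R_\theta\cap\mathcal V). \tag{5}$$

*The faces $Q\cup B_T$.* Use parallel transport to identify $\mathbb E$ with $\mathbb E_{(T+1,y_0)}$. The point $(T+1,y_0)$ lies outside $B_T$, so (A3) identifies this bundle with $\Lambda^+$ over $B_T$. Along $\Sigma$ this is the identification used to define $\mathbb F$.

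The sections $s$ thus become independent sections of $\Lambda^+\otimes\mathbb C$ near $\Gamma_T$. By the convergence statement in (A3), after translation they converge to the corresponding sections near $\Gamma\subset\mathbb R\times Y$. Those do not depend on $B$.

Fix a compact oriented manifold $Z^\circ$ with boundary $-Y$, and use it to cap off $B$ beyond $\Gamma_T$. The relative Pontryagin number of $(\Lambda^+,s)$ over the part beyond $\Gamma_T$ is then independent of $B$ and of large $T$. Apply (2) with this choice of $Z$. Then $\hat Z=\hat B\cup Z^\circ$, where $\chi(\hat B)=1+b$ and $\sigma(\hat B)=-b$. We get
$$p_1(\mathbb E;s)[Q\cup B_T]=\operatorname{def}(B)-b+C, \tag{6}$$
where $C$ does not depend on $B$.

*Proof of Proposition 7.1.* Add (5), (6) and the contribution $b$ of the links. The total is zero, so
$$\operatorname{def}(B)\pm D\psi_B=C',$$
where $C'$ depends only on the data on $\mathbb R\times Y$. Subtract the equations for $B_1$ and $B_0$. By (1), $\psi_{B_1}-\psi_{B_0}$ is a cocycle, so Lemma 7.2 completes the proof. ∎

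## 8. Proofs of the main results

*Proof of Theorem A.* Take the fillings $B_1$ and $B_0$ of Lemma 2.2. They are modelled on $X$ and on $S^1\times S^3$. By Propositions 7.1 and 4.2, $\operatorname{def}(B_1)=\operatorname{def}(B_0)$. By Proposition 6.1,
$$24\rho(X)\equiv\operatorname{def}(B_1)=\operatorname{def}(B_0)\equiv24\rho(S^1\times S^3)=0\pmod{48}.$$
Hence $\rho(X)=0$. ∎

*Proof of Corollary B.* Let $W$ be a simply connected homology cobordism from $Y$ to $Y'$. Then $W\cup_{Y'}-W$ is a simply connected homology cobordism from $Y$ to itself. Identifying its ends gives a closed manifold with $\pi_1=\mathbb Z$ and $H_2=0$, which has $Y$ as a cross-section. Theorem A applies. If $Y\#-Y$ bounds a contractible manifold, attaching a 3-handle along the connected sum sphere gives such a $W$. ∎

*Proof of Corollary C.* Consider a smooth normal cobordism from the identity to a homotopy equivalence $X\to S^1\times S^3$. Under Shaneson's isomorphism $L_5(\mathbb Z[\mathbb Z])\cong L_4(\mathbb Z)$ [Sh], its obstruction is $\sigma(Z)/8$, where $Z$ is the transverse preimage of $\mathrm{pt}\times S^3\times I$. The manifold $Z$ is spin, and its boundary is $S^3$ together with a cross-section of $X$. So the obstruction reduces to $\rho(X)$ modulo 2, and it is even by Theorem A.

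The group of normal invariants $[S^1\times S^3,G/O]\cong\mathbb Z$ is detected by the signature. So every smooth homotopy $S^1\times S^3$ admits such a normal cobordism. Summing along circles with copies of $\pm S^1\times K3$ changes the obstruction by any even integer, so we can make it zero. Five-dimensional surgery relative to the boundary then gives an h-cobordism. It is an s-cobordism because $\mathrm{Wh}(\mathbb Z)=0$. ∎

*Proof of Corollary D.* Surgery on the knot gives a closed manifold with $\pi_1=\mathbb Z$ and $H_2=0$. A capped-off Seifert hypersurface is a cross-section, and its Rohlin invariant is by definition that of the knot. ∎
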